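\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title[Anomalous transport in one-dimensional Hamiltonian systems]{Anomalous transport\\ in one-dimensional Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Green--Kubo heat conductivity and viscosity of the Fermi--Pasta--Ulam--Tsingou chain cannot both be finite. At any temperature and pressure, their sum reaches order $t^{1/4}$ by time $t$, up to logarithms. For the hard-point gas with alternating masses, the same bound holds for the heat conductivity alone. For the gas, and for the chain at almost every temperature and pressure, we also obtain a lower bound on sound damping with the predicted Kardar--Parisi--Zhang exponent $3/2$. The dynamics is deterministic, and no ergodicity or decay of correlations is assumed.
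\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The validity of Fourier's law for Hamiltonian dynamics is a classical open problem~\cite{BLR}. In one dimension, when momentum is conserved, the law is expected to fail. Simulations and mode-coupling theory indicate that, generically, the Green--Kubo integral for the heat conductivity grows like $t^{1/3}$ and sound of wavenumber $k$ is damped at rate $|k|^{3/2}$; see~\cite{LLP,NR,vB,Spohn}. To our knowledge, no divergence of transport coefficients has been proved for such dynamics outside integrable cases.

We prove this divergence for the two standard models of the subject: the Fermi--Pasta--Ulam--Tsingou (FPUT) chain and the diatomic hard-point gas. The gas is treated in Appendix~\ref{app:gas}, where we show that its Green--Kubo heat conductivity diverges.

\medskip
Let $V$ be a polynomial of even degree $n\ge4$ with positive leading coefficient. On the ring $\Z_N=\Z/N\Z$, the stretches and momenta $\omega_x=(r_x,p_x)\in\R^2$ of the FPUT chain evolve by
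\begin{equation}\label{eq:chain}
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}).
\end{equation}
Set $e_x:=\frac12p_x^2+V(r_x)$. For any inverse temperature $\beta>0$ and pressure $P\in\R$, the flow preserves the product Gibbs measure
\[\mu(d\omega)=\prod_{x\in\Z_N}Z^{-1}e^{-\beta(e_x+Pr_x)}\,dr_x\,dp_x.\]
We write $\E$ for the expectation under $\mu$, and $F(t)$ for an observable $F$ evaluated along the flow.

The stress $\sigma_x:=-V'(r_x)-P$ is centered. Let
\[\varpi_x=P_r\,(r_x-\E r_x)+P_e\,(e_x-\E e_x)\]
be its orthogonal projection in $L^2(\mu)$ on the span of $r_x-\E r_x$ and $e_x-\E e_x$. This defines the constants $P_r,P_e$. Once their projections on the three conserved fields are removed, the currents of energy and of momentum become
\[h_x:=\sigma_xp_{x+1},\qquad \zeta_x:=\sigma_x-\varpi_x.\]
Up to constant factors, the Green--Kubo heat conductivity and viscosity at time $t$ are
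\begin{equation}\label{eq:GK}
\kappa_N(t):=\frac1{Nt}\,\E\Big|\int_0^t\sum_xh_x(s)\,ds\Big|^2,\qquad
\eta_N(t):=\frac1{Nt}\,\E\Big|\int_0^t\sum_x\zeta_x(s)\,ds\Big|^2.
\end{equation}
Indeed, $\kappa_N(t)=2\int_0^t(1-\frac st)\sum_x\E[h_x(s)h_0]\,ds$ is twice the Ces\`aro mean of the Green--Kubo integral, and similarly for $\eta_N$. This formula also shows that $\kappa_N,\eta_N$ are Lipschitz uniformly in $N$. By a \emph{thermodynamic limit} $(\kappa,\eta)$ we mean any locally uniform limit point as $N\uparrow\infty$. Normal transport requires $\kappa$ and $\eta$ to be bounded. For a function $u$ of time, we write
\[u^*(t):=1+\sup_{0<s\le t}u(s).\]

Our first result rules out normal transport, with no restriction on $\beta$ or $P$.

\begin{theor}\label{th:GK}
There is $C<\infty$, depending only on $V,\beta,P$, such that for all $t\ge C$ and $N\ge4t$,
\begin{equation}\label{eq:main}
\kappa_N^*(t)^3\,\big(\kappa_N^*+\eta_N^*\big)\Big(\frac t{\kappa_N^*(t)}\Big)\ge\frac t{(\log t)^C}.
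\end{equation}
Consequently, the following holds in any thermodynamic limit.
\begin{enumerate}[(i)]
\item We have $(\kappa^*+\eta^*)(t)\ge t^{1/4}(\log t)^{-C}$ for all $t\ge C$, and
\[\limsup_{t\uparrow\infty}\,t^{-\alpha}(\kappa+\eta)(t)=\infty\qquad\text{for all $\alpha<2-\sqrt3=0.267\ldots$}\]
\item If $\eta(t)=o(t(\log t)^{-C})$, then the heat conductivity $\kappa$ is unbounded.
\end{enumerate}
\end{theor}

Our second result concerns sound. Define the sound speed $c$ and the right-moving sound mode $a$ by
\[c:=(\beta\,\E\varpi_0^2)^{1/2},\qquad a_x:=\varpi_x+cp_x.\]
For $k\in\frac{2\pi}N\Z$, the deviation of this mode from pure transport is measured by
\begin{equation}\label{eq:Delta}
\Delta_N(k,t):=\E\big|\hat a_k(t)-e^{ickt}\hat a_k\big|^2,\qquad \hat a_k:=N^{-1/2}\sum_xe^{ikx}a_x.
\end{equation}
Diffusive damping would give $\Delta_N(k,t)\lesssim k^2t$. Nonlinear fluctuating hydrodynamics~\cite{vB,Spohn} predicts instead that $\Delta_N$ is asymptotically a function of $|k|^{3/2}t$, as for the Kardar--Parisi--Zhang (KPZ) equation, whenever the self-coupling
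\[G:=2P_ec^3\beta^{-2}+c\,\E[\zeta_0a_0^2]\]
does not vanish. We obtain a lower bound in exactly this scaling.

\begin{theor}\label{th:KPZ}
We have $G\ne0$ outside a closed Lebesgue-null set of parameters $(\beta,P)$. If $G\ne0$, then for every $\theta>1$ there is $C<\infty$ with the following property. For all $\ell\ge C$ and $N\ge\ell^2$, there exist $k\in\frac{2\pi}N\Z$ and $t$ such that
\[\ell^{-1}\le k\le4\ell^{-1},\qquad C^{-1}\ell^{1/2}\le t\le C\ell^{3/2},\qquad \Delta_N(k,t)\ge C^{-1}(k^{3/2}t)^\theta.\]
\end{theor}

Taking $\theta$ close to $1$, we see that a uniform bound $\Delta_N(k,t)\lesssim|k|^zt$ fails for every $z>\frac32$. Next, the correlation $S_N(x,t):=\E[a_x(t)a_0]$ satisfies $\Delta_N(k,t)=2\sum_x(1-\cos k(x-ct))S_N(x,t)$. The choice $\theta=\frac43$ thus gives, at the times provided by the theorem,
\[\sum_x|x-ct|^2\,|S_N(x,t)|\ge C^{-1}t^{4/3},\]
where distances are measured on the circle.

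\begin{rem}[What is not proved]
The exponents in Theorem~\ref{th:GK} fall short of the predicted~$\frac13$. The lower bounds hold for running maxima, or at suitable times, rather than at every time. We prove no upper bound, and we do not treat stationary states between heat baths. For the chain, the divergence of $\kappa$ itself needs the assumption in~(ii). This assumption is weak: the bound $\eta(t)\lesssim t$ is trivial, and any polynomial decay of the total $\zeta$-autocorrelation suffices. We are however unable to verify it. For the hard-point gas no assumption is needed, see Theorem~\ref{th:gas}.
\end{rem}

\begin{rem}[Earlier work]
Anomalous transport has been proved for harmonic chains with conservative noise~\cite{BBO}, for a noisy chain with exponential interactions~\cite{BG}, and for the linearized phonon Boltzmann equation~\cite{LS}. The lower bound in~\cite{BG} has exponent $\frac14$ and uses the resolvent method of~\cite{LQSY}, which relies on the noise. For the asymmetric exclusion process, the exponent $\frac13$ was obtained by couplings in~\cite{BS}. The divergence found for deterministic chains in~\cite{PC} concerns the energy current before its projection on the momentum is removed, and gives no information on~\eqref{eq:GK}.

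The closest work is that of Doyon~\cite{Doyon}, which builds on Mazur's inequality~\cite{Mazur} and on Prosen's quadratic charges~\cite{Prosen}. It projects currents on products of conserved fields. This gives finite positive lower bounds on Green--Kubo coefficients, and it gives superdiffusive exponents under clustering assumptions taken from the expected phenomenology. We borrow from these works, and from mode-coupling theory, the idea of testing a current against the square of a sound mode. Our contribution is to carry this out with no assumption on the dynamics.
\end{rem}

The method is inspired by the derivation of the linearized Vlasov equation by Duerinckx and Jabin~\cite{DJ}, see also~\cite{BGS,DSR}. They control a quadratic term along a Hamiltonian flow by static tools only: conservation of $L^q$ norms under the Gibbs measure, orthogonality of Hoeffding components under a product measure, and interpolation between a small $L^2$ norm and conserved higher norms. In their setting the quadratic term turns out to be negligible. We use the same tools to reach the opposite conclusion. The heat current $h_x=\sigma_xp_{x+1}$ is a pure second-order Hoeffding component, and it has an explicit overlap with the energy of long sound waves. If the transport coefficients were small, this energy would be almost conserved. The overlap would then survive time averaging, which forces the conductivity to be large.

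\subsection*{Notation}
We write $\|\cdot\|_q$ for the norm of $L^q(\mu)$, $|\cdot|_q$ for that of $\ell^q(\Z_N)$, and $\nabla w(x):=w(x+1)-w(x)$. The distance from $x$ to $0$ on the ring is $|x|$. Given an observable $f=f_0$, its translates are $f_x=\tau_xf$, and $f[w]:=\sum_xw(x)f_x$. For extensive observables we use
\[\langle F,F'\rangle_N:=N^{-1}\Cov(F,F'),\qquad \nn F:=\langle F,F\rangle_N^{1/2}.\]
The conditional expectation given $(\omega_x)_{|x|\le R}$ is $\E_R$. Constants, including those implicit in $\lesssim$, are independent of $N$ and of all length and time scales.

\section{Equilibrium estimates}\label{sec:eq}
We collect here everything that will be needed about the model. Integration by parts gives $\E[\sigma_0r_0]=-\beta^{-1}$ and $\E[\sigma_0e_0]=P\beta^{-1}$. Hence $\varpi_0\ne0$ and
\[0<c^2=\beta\,\E[\sigma_0\varpi_0]=PP_e-P_r.\]
From~\eqref{eq:chain} we get $\dot e_x=(h_{x-1}+Pp_x)-(h_x+Pp_{x+1})$. The sound mode therefore obeys the conservation law
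\begin{equation}\label{eq:cons}
\dot a_x=(ca_{x-1}+j_{x-1})-(ca_x+j_x),
\end{equation}
with $j_x:=P_eh_x+c\,\zeta_x+c^2(p_{x+1}-p_x)$. Let $D_N$ be defined as in~\eqref{eq:GK} with the current $j$. As gradients sum to zero,
\begin{equation}\label{eq:D}
D_N\lesssim\kappa_N+\eta_N.
\end{equation}

We call an observable $f$ \emph{quasi-local} if $\E f=0$ and if, for all $q\ge2$ and $R\ge0$,
\[\|f\|_q\le q^C,\qquad\|f-\E_Rf\|_q\le q^Ce^{-R/(Cq)}.\]
For the chain, $a,h,j$ are centered polynomials in $\omega_0,\omega_1$, so they are quasi-local. The tails are allowed for the sake of the appendix. The coupling of $f$ to the squared sound mode is
\[\gamma(f):=\sum_{y,z}\E[f_0a_ya_z]=N^{-1}\E\big[f[1]\,a[1]^2\big].\]

\begin{lem}[Static bounds]\label{lem:static}
Let $f$ be quasi-local, let $u,w:\Z_N\to\R$, and let $q\ge2$.
\begin{enumerate}[(i)]
\item We have $\|f[w]\|_q\le q^C|w|_2$.
\item We have $\big|\E\big[f[u]\,a[w]^2\big]-\gamma(f)\sum_xu(x)w(x)^2\big|\lesssim|u|_\infty|w|_2|\nabla w|_2$.
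\item If $R_0\ge1$ and $\|F-\E_RF\|_2\lesssim R^{-9}$ for all $R\ge R_0$, then
\[\nn{\textstyle\sum_x\tau_xF}\lesssim R_0^{1/2}\|F\|_2+R_0^{-8}.\]
\item If two random variables satisfy $\|X\|_p+\|Y\|_p\le p^C$ for all $p\ge2$, then
\[\|X^2-Y^2\|_2\le q^{C'}\|X-Y\|_2^{1-1/q}.\]
\end{enumerate}
\end{lem}

\begin{lem}[Couplings]\label{lem:coupling}
We have $\gamma(h)=2c^3\beta^{-2}>0$ and $\gamma(j)=G$. Moreover, $G$ is a real-analytic function of $(\beta,P)$ that does not vanish identically.
\end{lem}

The only dynamical input is an almost linear light cone, of the kind obtained in~\cite{MPPT,BM}.

\begin{lem}[Light cone]\label{lem:cone}
There is $b\ge1$ such that, for $f\in\{a,j\}$, $R\ge3$, and $0\le s\le R(\log R)^{-b}$,
\[\|f(s)-\E_Rf(s)\|_4\lesssim R^{-10}.\]
\end{lem}

\subsection{Proof of Lemma~\ref{lem:static}}
For~(i), write $f=\sum_{R\ge0}f^R$, with $f^0:=\E_0f$ and $f^R:=\E_Rf-\E_{R-1}f$. Each $f^R$ is centered and $\|f^R\|_q\le q^Ce^{-R/(Cq)}$. A greedy coloring splits $\Z_N$ into at most $4R+1$ classes whose points are more than $2R$ apart. Within a class, the translates of $f^R$ are independent. The Marcinkiewicz--Zygmund inequality for independent centered variables, $\|\sum_iX_i\|_q^2\lesssim q\sum_i\|X_i\|_q^2$, then yields
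\[\|f^R[w]\|_q\lesssim(R+1)\,q^{1/2}\|f^R\|_q|w|_2,\]
and we sum over $R$.

For~(ii), note that one of the three points $0,y,z$ lies at distance at least $d:=\frac14(|y|+|z|)$ from the other two. Condition each of $f_0,a_y,a_z$ on the sites within distance $d/3$ of its base point. If $d>0$, the product of the three conditioned variables has mean zero by independence. Hence $|\E[f_0a_ya_z]|\lesssim e^{-d/C}$. It remains to write
\[\E\big[f[u]\,a[w]^2\big]=\sum_{y,z}\E[f_0a_ya_z]\sum_xu(x)w(x+y)w(x+z)\]
and to use $|w(\cdot+y)-w|_2\le|y|\,|\nabla w|_2$.

For~(iii), if $F'$ depends only on the sites $|x|\le R$ with $R\ge1$, then $\Cov(\tau_xF',F')=0$ for $|x|>2R$, so that $\nn{\sum_x\tau_xF'}^2\le5R\|F'\|_2^2$. Apply this to each term of
\[F=\E_{R_0}F+\sum_{i\ge0}(\E_{2^{i+1}R_0}F-\E_{2^iR_0}F).\]

For~(iv), set $Z:=|X|+|Y|$. Then $|X^2-Y^2|\le|X-Y|^{1-1/q}Z^{1+1/q}$, and H\"older's inequality gives
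\[\|X^2-Y^2\|_2\le\|X-Y\|_2^{1-1/q}\|Z\|_{2q+2}^{1+1/q}.\]
The moment assumption bounds the last factor by $q^{C'}$.\qed

\subsection{Proof of Lemma~\ref{lem:coupling}}
Since $h_0=\sigma_0p_1$ is a product of centered functions of two different sites, only the pairs $\{y,z\}=\{0,1\}$ contribute to $\gamma(h)$. Thus
\[\gamma(h)=2\,\E[\sigma_0a_0]\,\E[p_1a_1]=2c^3\beta^{-2}.\]
Similarly $\gamma(\zeta)=\E[\zeta_0a_0^2]$, while $\gamma$ vanishes on gradients. Hence $\gamma(j)=G$. The one-site moments are analytic in $(\beta,P)$, the covariance matrix of $(r_0,e_0)$ is invertible, and $c>0$. Therefore $G$ is analytic.

To see that $G\not\equiv0$, fix $-P$ so large that $V(r)+Pr$ has a unique minimizer $\bar r$, with $v_2:=V''(\bar r)>0$ and $v_3:=V'''(\bar r)>0$. Let $\beta\uparrow\infty$. By Laplace's method, $X:=\sqrt{\beta v_2}\,(r_0-\bar r)$ and $Y:=\sqrt\beta\,p_0$ converge with all their moments to independent standard Gaussians. As polynomials in $(X,Y)$,
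\[\beta\big(\sigma_0+v_2(r_0-\bar r)\big)\to-\tfrac{v_3}{2v_2}X^2,\qquad
\beta\big(e_0+Pr_0-V(\bar r)-P\bar r\big)\to\tfrac12(X^2+Y^2).\]
Under the Gaussian law, the projection of $X^2$ on the span of $1$, $X$, $X^2+Y^2$ is $\frac12(X^2+Y^2)$. It follows that
\[P_e\to-\tfrac{v_3}{2v_2},\qquad c^2\to v_2,\qquad\beta\zeta_0\to-\tfrac{v_3}{4v_2}(X^2-Y^2),\qquad\sqrt\beta\,a_0\to\sqrt{v_2}\,(Y-X).\]
The Gaussian mean of $(X^2-Y^2)(Y-X)^2$ vanishes by symmetry, so $\beta^2G\to-v_3\sqrt{v_2}\ne0$.\qed

\subsection{Proof of Lemma~\ref{lem:cone}}
We take $b=n-1$, and we may assume that $R$ is large. Let $\omega'$ be obtained from $\omega$ by resampling the sites $|x|>R$. By Jensen's inequality, it suffices to bound $f(s;\omega)-f(s;\omega')$ in $L^4$.

Set $X_x:=|r_x|+|p_x|$. For any $\lambda>0$, the invariance of $\mu$ gives
\begin{equation}\label{eq:sup}
\E\sup_{0\le u\le s}e^{\lambda X_x(u)}\le\E e^{\lambda X_x}+\lambda s\,\E\big[|\dot X_x|e^{\lambda X_x}\big]\lesssim_\lambda R.
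\end{equation}
Let $\Omega$ be the event that $X_x(u)\le\log R$ for both copies, for all $|x|\le R+1$ and all $u\in[0,s]$. Taking $\lambda=82$, we find that $\Omega^c$ has probability $O(R^{-80})$. By H\"older's inequality and invariance, its contribution to the $L^4$ norm is $O(R^{-10})$.

On $\Omega$, let $d_i:=\max_{|x|\le i}(|r_x-r'_x|+|p_x-p'_x|)$ and $m:=\lfloor R\rfloor$. For $1\le i\le m$ and $u\le s$, equation~\eqref{eq:chain} gives
\[d_i(u)\le C(\log R)^{n-2}\int_0^ud_{i+1},\]
while $d_{m+1}\le2\log R$. By iteration,
\[d_1(s)\le2(\log R)\frac{(CR/\log R)^m}{m!}\le e^{-R}.\]
Since $f$ is a polynomial in $\omega_0,\omega_1$, this proves the claim.\qed

\section{A priori estimates on the acoustic energy}\label{sec:apriori}
Our aim is now to bound the rate of change of the energy of long sound waves in terms of the Green--Kubo coefficient $D_N$. Given a real Schwartz function $\phi$, a scale $1\le\ell\le N$, and a center $y\in\R/N\Z$, consider the wave packet
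\[A^\phi_y:=a[\phi_{\ell,y}],\qquad\phi_{\ell,y}(x):=\ell^{-1/2}\sum_{m\in\Z}\phi\Big(\frac{x-y+mN}\ell\Big).\]
A derivative or finite difference of $\phi_{\ell,y}$ of order $i$ is $O(\ell^{-i})$ in $\ell^2(\Z_N)$ and $O(\ell^{-i-1/2})$ in $\ell^\infty(\Z_N)$. In the frame moving at the speed of sound, \eqref{eq:cons} yields
\begin{equation}\label{eq:AB}
\frac d{ds}A^\phi_{y+cs}(s)=B^\phi_{y+cs}(s),\qquad B^\phi_y:=j[\nabla\phi_{\ell,y}]+c\,a[\nabla\phi_{\ell,y}-\phi_{\ell,y}'].
\end{equation}
By Lemma~\ref{lem:static}(i) and the conservation of $L^q$ norms, we have at all times
\begin{equation}\label{eq:moments}
\|A^\phi_y(s)\|_q\le q^C\quad(q\ge2),\qquad\|B^\phi_y(s)\|_4\lesssim\ell^{-1}.
\end{equation}

In the rest of this section we fix $\phi\in C_c^\infty(-1,1)$ with $\int\phi^2=1$, and we drop the superscript. The acoustic energy at scale $\ell$ is
\[Q:=\int_0^NA_y^2\,dy=\sum_x\tau_x\int_0^1A_y^2\,dy.\]

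\begin{prop}\label{prop:Q}
Let $\ell$ be large enough and $N\ge4\ell$. Then, for all $s\ge0$,
\begin{equation}\label{eq:Qstatic}
\langle h[1],Q\rangle_N=\gamma(h)+O(\ell^{-1}),\qquad\nn Q\lesssim\ell^{1/2},\qquad\nn{Q(s)-Q}\lesssim s\,\ell^{-1/2},
\end{equation}
and for all $s\ge1$,
\begin{equation}\label{eq:Qdyn}
\nn{Q(s)-Q}^2\le(\log\ell)^C\,D_N^*(\ell)\,\frac s\ell\Big(1+\frac s\ell\Big).
\end{equation}
\end{prop}

We abbreviate $D:=D_N^*(\ell)$ and $L:=(2\log\ell)^b$. Distinguishing the cases $R\le\ell^2$ and $R>\ell^2$, we see that, for $\ell$ large,
\begin{equation}\label{eq:L}
\text{Lemma~\ref{lem:cone} applies to all times in $[0,s]$ whenever $1\le s\le\ell$ and $R\ge sL$.}
\end{equation}
The proposition is proved in Section~\ref{sec:proofQ}, after a preliminary bound on currents.

\subsection{Currents at small wavenumber}
The coefficient $D_N$ only sees the total current, whereas~\eqref{eq:AB} involves currents of nonzero wavenumber. The next lemma shows that the total current controls the others as long as the wavelength exceeds the size of the light cone.

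\begin{lem}\label{lem:k}
For all $0<s\le\ell$ and $w:\Z_N\to\R$, the integrated current $I_s[w]:=\int_0^sj[w](u)\,du$ satisfies
\[\|I_s[w]\|_2\lesssim(Ds)^{1/2}\big(|w|_2+sL|\nabla w|_2\big).\]
\end{lem}

\begin{proof}
Set $F_s:=\int_0^sj_0(u)\,du$ and $\Gamma_s(x):=\E[F_s\,\tau_xF_s]$, which is even in $x$. For $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]$, let
\[\hat\Gamma_s(k):=\sum_xe^{ikx}\Gamma_s(x)=\frac1N\Big\|\sum_xe^{ikx}\tau_xF_s\Big\|_2^2\ge0.\]
The definition of $D$, the triangle inequality, and the invariance of $\mu$ give
\begin{equation}\label{eq:Gamma}
\hat\Gamma_s(0)\le Ds,\qquad\hat\Gamma_s(k)\lesssim s^2,\qquad\hat\Gamma_{ms}(k)\le m^2\hat\Gamma_s(k)\quad\text{for integers $m\ge1$}.
\end{equation}
By Plancherel's identity, it suffices to find $H$ with $1\le H\lesssim D$ such that, for all $s\le\ell$,
\begin{equation}\label{eq:ind}
\hat\Gamma_s(k)\le Hs\big(1+(ksL)^2\big)\qquad\text{for all $k$}.
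\end{equation}

\medskip\noindent
{\bf Step~1:} Self-improvement. If~\eqref{eq:ind} holds for some $s\in[1,\ell]$ and $H\ge1$, then
\begin{equation}\label{eq:improve}
\hat\Gamma_s(k)\le Ds+C_0Hs\,(ksL)^2\qquad\text{for all $k$},
\end{equation}
where $C_0$ does not depend on $s$ or $H$.

Set $R:=sL$. The claim is immediate if $k=0$ or $|k|R\ge\frac1{10}$. We thus assume $0<|k|R<\frac1{10}$, which forces $N>60R$. Pick $\chi\in C_c^\infty(-4,4)$ with $0\le\chi\le1$ and $\chi=1$ on $[-3,3]$. For $-\frac N2<x\le\frac N2$, set
\[g(x):=(1-\cos kx)\,\chi(x/R).\]
If $|x|\ge3R$, we use~\eqref{eq:L} with radius $|x|/3$ to approximate $F_s$ and $\tau_xF_s$ by independent centered variables. This gives $|\Gamma_s(x)|\lesssim s^2|x|^{-10}$, and hence
\[\hat\Gamma_s(0)-\hat\Gamma_s(k)=\sum_x(1-\cos kx)\Gamma_s(x)=\sum_xg(x)\Gamma_s(x)+O(k^2).\]
Since $|k|R\le1$, we have $|g^{(i)}|\lesssim k^2R^{2-i}$ for $0\le i\le4$. After four summations by parts, we get $|\hat g(k')|\lesssim k^2R^3(1+R|k'|)^{-4}$. Now use $\hat\Gamma_s\ge0$ and~\eqref{eq:ind}:
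\[\Big|\sum_xg(x)\Gamma_s(x)\Big|\le\frac1N\sum_{k'}|\hat g(k')|\,\hat\Gamma_s(k')\lesssim Hs\,\frac{k^2R^3}N\sum_{k'}(1+R|k'|)^{-2}\lesssim Hs\,k^2R^2.\]
Together with $\hat\Gamma_s(0)\le Ds$, this is~\eqref{eq:improve}.

\medskip\noindent
{\bf Step~2:} Induction on the time scale.\\
Fix an integer $m\ge\max(2,C_0)$ and let $H:=C_1mD$. For $C_1\ge1$ large enough, \eqref{eq:ind} holds for all $s\le m$ by the second bound in~\eqref{eq:Gamma}. If it holds for some $s\in[1,\ell/m]$, then~\eqref{eq:Gamma} and~\eqref{eq:improve} give
\[\hat\Gamma_{ms}(k)\le ms\Big(mD+\frac{C_0H}m(kmsL)^2\Big)\le Hms\big(1+(kmsL)^2\big),\]
so it holds for $ms$. Every time in $(m,\ell]$ is reached in this way from a time in $(1,m]$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Q}}\label{sec:proofQ}
Set $s_0:=\ell/L\ge1$ and $R_0:=2(c+2)\ell$. The argument has three steps.

\medskip\noindent
{\bf Step~1:} Localization and proof of~\eqref{eq:Qstatic}.\\
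Let $0\le y\le1$ and $0\le s\le s_0$, and let $X$ be one of $A_y$, $B_y$, $A_{y+cs}(s)$. It is a sum over sites $|x|\le R_0/2$, with weights of total mass $O(\ell^{1/2})$. For $R\ge R_0$, apply~\eqref{eq:L} with radius $R/2$ to each term. This gives $\|X-\E_RX\|_4\lesssim R^{-9}$. In view of~\eqref{eq:moments}, Lemma~\ref{lem:static}(iii) then applies to any product $F$ of two such variables, and to differences and $y$-averages of such products:
\begin{equation}\label{eq:ext}
\nn{\textstyle\sum_x\tau_xF}\lesssim\ell^{1/2}\|F\|_2+\ell^{-8}.
\end{equation}
The choice $F=\int_0^1A_y^2\,dy$ gives $\nn Q\lesssim\ell^{1/2}$. Since $Q(s)=\int_0^NA_{y+cs}(s)^2\,dy$, we have $\dot Q=2\int_0^NA_yB_y\,dy$. The choice $F=\int_0^1A_yB_y\,dy$ thus gives $\nn{\dot Q}\lesssim\ell^{-1/2}$, and the last bound in~\eqref{eq:Qstatic} follows by invariance. Finally, Lemma~\ref{lem:static}(ii) with $u=1$ yields
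\[\langle h[1],Q\rangle_N=\int_0^1\E\big[h[1]\,A_y^2\big]\,dy=\gamma(h)\int\phi^2+O(\ell^{-1}).\]

\medskip\noindent
{\bf Step~2:} Transport of one wave packet. For all $y$ and $0\le s\le s_0$,
\begin{equation}\label{eq:packet}
\|A_{y+cs}(s)-A_y\|_2\lesssim(Ds)^{1/2}\ell^{-1}.
\end{equation}
We integrate~\eqref{eq:AB} in time. The second term of $B$ contributes $O(s\ell^{-2})$, which is admissible. For the first term, set $w_u:=\nabla\phi_{\ell,y+cu}$ and integrate by parts:
\[\int_0^sj[w_u](u)\,du=I_s[w_s]-\int_0^sI_u[\partial_uw_u]\,du.\]
As $sL\le\ell$, Lemma~\ref{lem:k} bounds the $L^2$ norm of the right-hand side by $C(Ds)^{1/2}(\ell^{-1}+s\ell^{-2})$. This proves~\eqref{eq:packet}.

\medskip\noindent
{\bf Step~3:} Proof of~\eqref{eq:Qdyn}.\\
Let $1\le s\le s_0$. We interpolate between~\eqref{eq:packet} and the conserved moments~\eqref{eq:moments}, using Lemma~\ref{lem:static}(iv) with $q=\log\ell$. Since $(Ds)^{1/2}\ell^{-1}\ge\ell^{-1}$ and $\ell^{1/q}=e$, we get
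\[\|A_{y+cs}(s)^2-A_y^2\|_2\le(\log\ell)^C(Ds)^{1/2}\ell^{-1}.\]
Now apply~\eqref{eq:ext} to $F=\int_0^1(A_{y+cs}(s)^2-A_y^2)\,dy$. The result is
\[\nn{Q(s)-Q}\le(\log\ell)^C(Ds/\ell)^{1/2}.\]
For $s>s_0$, cut $[0,s]$ into $\lceil s/s_0\rceil$ equal intervals, whose length lies in $[s_0/2,s_0]$. The triangle inequality and invariance give the same bound with an extra factor $2(s/s_0)^{1/2}=2(sL/\ell)^{1/2}$.\qed

\section{Anomalous transport}\label{sec:proofs}
Both theorems follow from a variant of Mazur's inequality~\cite{Mazur} for almost conserved quantities. Comparing a current directly with its time average would lose too much. Instead we double the averaging time step by step, so that each error involves a current that has already been averaged. A doubling of this kind, in space, underlies the second-order Boltzmann--Gibbs principle of~\cite{GJ}.

\begin{lem}\label{lem:dyadic}
Let $(U_s)$ be a strongly continuous group of linear isometries of a real Hilbert space, and let $M_s:=\frac1s\int_0^sU_u\,du$. For all vectors $J,Q$ and all $t>0$,
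\[|\langle J,Q\rangle|\le\|M_tJ\|\,\|Q\|+\frac12\sum_{s\in\{t/2,\,t/4,\,\ldots\}}\|M_sJ\|\,\|U_sQ-Q\|.\]
\end{lem}

\begin{proof}
From $M_{2s}=\frac12(1+U_s)M_s$ we get
\[\langle M_sJ,Q\rangle-\langle M_{2s}J,Q\rangle=\tfrac12\langle M_sJ,Q-U_{-s}Q\rangle.\]
Sum over $s$, and use $\|Q-U_{-s}Q\|=\|U_sQ-Q\|$ and $M_sJ\to J$ as $s\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:GK}}
Let $K:=\kappa_N^*(t)$. We may assume $K\le t^{1/3}$, since otherwise~\eqref{eq:main} is trivial. Set
\[\ell:=\varepsilon t/K,\]
where the constant $\varepsilon\in(0,1)$ is chosen below. Then $\varepsilon t^{2/3}\le\ell\le t$, so Proposition~\ref{prop:Q} applies for $t$ large.

We use Lemma~\ref{lem:dyadic} in $L^2(\mu)$ modulo constants, with scalar product $\langle\cdot,\cdot\rangle_N$ and $U_sF=F(s)$. We take for $J$ the total heat current $h[1]$, and for $Q$ the acoustic energy. We have $\nn{M_sJ}\le\nn J\lesssim1$ and, by definition,
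\[\nn{M_sJ}^2=\kappa_N(s)/s\le K/s\qquad\text{for $s\le t$}.\]
By~\eqref{eq:Qstatic}, the dyadic times $s<1$ contribute $O(\ell^{-1/2})$ in total. There are $O(\log t)$ other dyadic times, and by~\eqref{eq:Qdyn} each of them contributes at most
\[(\log t)^C\Big(\frac{KD_N^*(\ell)}\ell\Big)^{1/2}\Big(1+\frac t\ell\Big)^{1/2}.\]
Inserting the value of $\ell$, we obtain
\[\gamma(h)\le C\varepsilon^{1/2}+C\ell^{-1/2}+\varepsilon^{-1}(\log t)^C\Big(\frac{K^3D_N^*(\ell)}t\Big)^{1/2},\]
with $C$ independent of $\varepsilon$. Since $\gamma(h)>0$, we can choose $\varepsilon$ small and then $t$ large so that the first two terms add up to at most $\frac12\gamma(h)$. Hence
\begin{equation}\label{eq:mainD}
K^3D_N^*(t/K)\ge t(\log t)^{-C},
\end{equation}
and~\eqref{eq:main} follows from~\eqref{eq:D}.

Inequality~\eqref{eq:main} passes to locally uniform limits. Its left-hand side is at most $\kappa^*(t)^3(\kappa^*+\eta^*)(t)$, which gives~(ii) and the first part of~(i). Finally, suppose that $\kappa+\eta=O(t^\alpha)$ for some $\alpha\in(0,1)$. The left-hand side of~\eqref{eq:main} is then $O(\kappa^*(t)^{3-\alpha}t^\alpha)=O(t^{4\alpha-\alpha^2})$. This forces $4\alpha-\alpha^2\ge1$, that is, $\alpha\ge2-\sqrt3$.\qed

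\subsection{Proof of Theorem~\ref{th:KPZ}}
The first assertion follows from Lemma~\ref{lem:coupling}. For the second, we apply Lemma~\ref{lem:dyadic} to a single wave packet in the moving frame. No light cone is needed.

Choose real Schwartz functions $\phi,\psi$ with Fourier transforms supported in $\{1\le|\xi|\le4\}$ and with $\int\phi'\psi^2=1$. Such functions exist: if $\hat\psi\ge0$ is even, nonzero, and supported in $\{1\le|\xi|\le2\}$, then the Fourier transform of $\psi^2$ does not vanish identically on $(2,4)$. On $L^2(\mu\otimes\frac{dy}N)$, where $y\in\R/N\Z$, consider
\[(U_sF)_y:=F_{y+cs}(s),\qquad J:=B^\phi,\qquad Q:=(A^\psi)^2.\]
Apply Lemma~\ref{lem:static}(ii) to both terms of $B^\phi$. As $N\ge\ell^2$, the errors due to periodization are smaller than any power of $\ell^{-1}$, and we find
\begin{equation}\label{eq:overlap}
\langle J,Q\rangle=G\,\ell^{-3/2}+O(\ell^{-5/2}).
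\end{equation}

By~\eqref{eq:AB}, we have $M_sJ=s^{-1}(U_sA^\phi-A^\phi)$. The Poisson summation formula and Parseval's identity in $y$ give
\begin{equation}\label{eq:Parseval}
\|U_sA^\phi-A^\phi\|^2=\frac\ell N\sum_{k\in\frac{2\pi}N\Z}|\hat\phi(\ell k)|^2\Delta_N(k,s)\lesssim\bar\Delta(s):=\max_{1\le\ell k\le4}\Delta_N(k,s),
\end{equation}
and the same holds for $\psi$. Fix $q\ge2$ so large that $\rho:=1-\frac1{2q}$ satisfies $\theta\rho>1$. Combining~\eqref{eq:Parseval} with~\eqref{eq:moments} and Lemma~\ref{lem:static}(iv), we get
\begin{equation}\label{eq:term1}
\|M_sJ\|\,\|U_sQ-Q\|\lesssim s^{-1}\bar\Delta(s)^\rho.
\end{equation}
On the other hand, \eqref{eq:AB} and~\eqref{eq:moments} directly yield
\begin{equation}\label{eq:term2}
\|M_sJ\|\,\|U_sQ-Q\|\lesssim s\,\ell^{-2},\qquad\|M_sJ\|\,\|Q\|\lesssim s^{-1}.
\end{equation}

Given $\Lambda\ge1$, let
\[\lambda:=\max\Big\{(\ell^{-3/2}s)^{-\theta}\bar\Delta(s)\;:\;\Lambda^{-1}\ell^{1/2}\le s\le\Lambda\ell^{3/2}\Big\}.\]
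We apply Lemma~\ref{lem:dyadic} with $t=\Lambda\ell^{3/2}$. We use~\eqref{eq:term2} for the first term and for the dyadic times $s<\Lambda^{-1}\ell^{1/2}$. For the remaining times we use~\eqref{eq:term1}, which gives a geometric sum dominated by its largest time because $\theta\rho>1$. Multiplying by $\ell^{3/2}$ and recalling~\eqref{eq:overlap}, we arrive at
\[|G|\lesssim\ell^{-1}+\Lambda^{-1}+\lambda^\rho\Lambda^{\theta\rho-1}.\]
If $G\ne0$, we fix $\Lambda$ large and conclude that $\lambda\gtrsim1$ for all large $\ell$. This is the desired bound.\qed

\appendix
\section{The diatomic hard-point gas}\label{app:gas}
We finally consider point particles on the circle $\R/N\Z$ with positions $y_i$, velocities $v_i$, and masses $m_i$ alternating between two given positive values with mean $\bar m$. The particles move freely and collide elastically. This is a billiard in a polyhedron. Its flow is therefore defined almost everywhere, with finitely many binary collisions in bounded time, and it preserves the Liouville measure; see~\cite[Chapter~6]{CFS}. Simulations of this gas led to conflicting conclusions about Fourier's law~\cite{Dhar,GHN,GNY}.

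We construct its Gibbs state as a function of independent variables. Take a Poisson process of intensity $2$ on the circle. Mark each point independently with one of the two masses $m$, chosen uniformly, and with a standard Gaussian $\xi$. Let $\omega_x$ be the restriction of this marked process to $[x,x+1)$. Keep only the points whose mass differs from that of the preceding Poisson point, and give them the velocity $\xi/\sqrt{\beta m}$. The positions of nonempty alternating configurations then have constant density $e^{-N}$, and the velocities are Maxwellian. Up to the exponentially small weight of the empty configuration, this is the grand-canonical Gibbs measure. It is invariant, and the mean number of particles is $N(1-e^{-2N})$.

Set $c^2:=3/(\beta\bar m)$. The energy current, with its projection on the momentum removed, is
\[h_x:=\sum_{i:\,y_i\in[x,x+1)}g_i,\qquad g_i:=\tfrac12m_i(v_i^3-c^2v_i),\]
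and $\kappa_N$ is again defined by~\eqref{eq:GK}. In terms of the tent function $T(y):=(1-|y|)_+$, the sound mode is
\[a_x:=\sum_iT(y_i-x)\alpha_i-\E\sum_iT(y_i-x)\alpha_i,\qquad\alpha_i:=m_iv_i^2+c\,m_iv_i,\]
and $\Delta_N$ is defined by~\eqref{eq:Delta}. Here the total momentum current is twice the energy and is thus conserved. There is no viscosity, and the conductivity itself must diverge.

\begin{theor}\label{th:gas}
For any two positive masses and any $\beta>0$, there is $C<\infty$ such that
\[\kappa_N^*(t)\ge t^{1/4}(\log t)^{-C}\qquad\text{for all $t\ge C$ and $N\ge4t$}.\]
In any thermodynamic limit, $\limsup_{t\uparrow\infty}t^{-\alpha}\kappa(t)=\infty$ for all $\alpha<2-\sqrt3$. Moreover, the lower bound on $\Delta_N$ in Theorem~\ref{th:KPZ} holds.
\end{theor}

Sections~\ref{sec:apriori} and~\ref{sec:proofs}, as well as Lemma~\ref{lem:static}, use only the following facts:
\begin{enumerate}[(a)]
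\item the $\omega_x$ are independent, and the flow is stationary and commutes with translations;
\item the conservation law~\eqref{eq:cons} holds, and $a,h,j$ are quasi-local;
\item the conclusion of Lemma~\ref{lem:cone} holds;
\item $\gamma(h)$ and $|\gamma(j)|$ are bounded below by positive constants.
\end{enumerate}
Item~(a) is clear. We check the others below, together with $D_N=4\kappa_N$. Theorem~\ref{th:gas} then follows from~\eqref{eq:mainD} and from the proof of Theorem~\ref{th:KPZ}.

\subsection{Conservation law and couplings}
Collisions preserve the sum of the $\alpha_i$ of the two colliding particles, which occupy the same position. Hence $a_x$ is absolutely continuous in time, with
\[\dot a_x=\Phi_{x-1}-\Phi_x,\qquad\Phi_x:=\sum_{i:\,y_i\in[x,x+1)}v_i\alpha_i.\]
This is~\eqref{eq:cons} with $j_x:=\Phi_x-\E\Phi_x-ca_x$. Since $v_i\alpha_i=c\alpha_i+2g_i$ and $\sum_xT(\cdot-x)=1$, we have $j[1]=2h[1]$. It follows that $D_N=4\kappa_N$ and $\gamma(j)=2\gamma(h)$.

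To compute $\gamma(h)$, let $\E'$ denote the expectation over velocities at fixed positions and masses. Gaussian moments give $\E'g_i=0$, $\E'\alpha_i=\beta^{-1}$, and
\[\E'[g_i\alpha_i]=\frac{3c}{2\beta^2}\Big(1-\frac{m_i}{\bar m}\Big),\qquad\E'[g_i\alpha_i^2]=\frac c{\beta^3}\Big(15-\frac{9m_i}{\bar m}\Big).\]
As the two masses occur equally often, we have $\sum_i\E'[g_i\alpha_i]=0$. Expanding the square then gives $\E'[h[1]\,a[1]^2]=\sum_i\E'[g_i\alpha_i^2]$, and therefore
\[\gamma(h)=6c\beta^{-3}(1-e^{-2N}).\]

\subsection{Quasi-locality and light cone}
Each of $a_0,h_0,j_0$ is bounded by $C+C\sum(1+|\xi|^3)$, where the sum runs over the Poisson points in $[-1,1]$. Their $L^q$ norms are thus at most $q^C$. Let $R$ be large, and let $\omega'$ be obtained from $\omega$ by resampling the sites $|x|>R$. We may assume that there are such sites. The two gas configurations agree on $[-\frac R2,\frac R2]$ as soon as there is a Poisson point in $[-R+1,-\frac R2)$. This fails with probability $O(e^{-R})$, and H\"older's inequality shows that $a,h,j$ are quasi-local.

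We turn to Lemma~\ref{lem:cone}, with $b=2$. The local energy $X_x:=\sum_iT(y_i-x)m_iv_i^2$ has a finite exponential moment. It is absolutely continuous in time, with $|\dot X_x|\le\sum_{|y_i-x|\le1}m_i|v_i|^3$. Hence~\eqref{eq:sup} holds for some small $\lambda>0$. Outside an event of probability $O(R^2e^{-\lambda(\log R)^2})$, both copies therefore satisfy $X_x(u)\le(\log R)^2$ for all $|x|\le R$ and $u\le s$. In that case, all particles in $[-\frac R2,\frac R2]$ have speed at most $C_2\log R$ during $[0,s]$.

No particle can then enter the space-time region $\{|y|<\frac R2-2C_2u\log R\}$ through its lateral boundary. Since particles interact only at contact, the motion in this region is determined by the initial configuration in $[-\frac R2,\frac R2]$. For $s\le R(\log R)^{-2}$ and $R$ large, the region contains $[-1,1]$ at time $s$. Thus, for $f\in\{a,j\}$, we have $f(s;\omega)=f(s;\omega')$ outside an event of probability $O(R^{-80})$. The required $L^4$ bound follows from H\"older's inequality and invariance.\qed

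\begin{thebibliography}{99}

\bibitem{BS}
M.~Bal\'azs and T.~Sepp\"al\"ainen.
Order of current variance and diffusivity in the asymmetric simple exclusion process.
{\em Ann. of Math.}, 171:1237--1265, 2010.

\bibitem{BBO}
G.~Basile, C.~Bernardin, and S.~Olla.
Momentum conserving model with anomalous thermal conductivity in low dimensional systems.
{\em Phys. Rev. Lett.}, 96:204303, 2006.

\bibitem{BG}
C.~Bernardin and P.~Gon\c{c}alves.
Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions.
{\em Comm. Math. Phys.}, 325:291--332, 2014.

\bibitem{BGS}
T.~Bodineau, I.~Gallagher, and L.~Saint-Raymond.
From hard sphere dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the Boltzmann--Grad limit.
{\em Ann. PDE}, 3:Paper No.~2, 2017.

\bibitem{BLR}
F.~Bonetto, J.~L. Lebowitz, and L.~Rey-Bellet.
Fourier's law: a challenge to theorists.
In {\em Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.

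\bibitem{BM}
P.~Butt\`a and C.~Marchioro.
Dynamics of infinite classical anharmonic crystals.
{\em J. Stat. Phys.}, 164:680--692, 2016.

\bibitem{CFS}
I.~P. Cornfeld, S.~V. Fomin, and Ya.~G. Sinai.
{\em Ergodic Theory}. Springer, 1982.

\bibitem{Dhar}
A.~Dhar.
Heat conduction in a one-dimensional gas of elastically colliding particles of unequal masses.
{\em Phys. Rev. Lett.}, 86:3554, 2001.

\bibitem{Doyon}
B.~Doyon.
Diffusion and superdiffusion from hydrodynamic projections.
{\em J. Stat. Phys.}, 186:Paper No.~25, 2022.

\bibitem{DJ}
M.~Duerinckx and P.-E. Jabin.
Singular mean-field limits for fluctuations around equilibrium.
Preprint, arXiv:2605.28979.

\bibitem{DSR}
M.~Duerinckx and L.~Saint-Raymond.
Lenard--Balescu correction to mean-field theory.
{\em Probab. Math. Phys.}, 2:27--69, 2021.

\bibitem{GHN}
P.~L. Garrido, P.~I. Hurtado, and B.~Nadrowski.
Simple one-dimensional model of heat conduction which obeys Fourier's law.
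{\em Phys. Rev. Lett.}, 86:5486, 2001.

\bibitem{GJ}
P.~Gon\c{c}alves and M.~Jara.
Nonlinear fluctuations of weakly asymmetric interacting particle systems.
{\em Arch. Ration. Mech. Anal.}, 212:597--644, 2014.

\bibitem{GNY}
P.~Grassberger, W.~Nadler, and L.~Yang.
Heat conduction and entropy production in a one-dimensional hard-particle gas.
{\em Phys. Rev. Lett.}, 89:180601, 2002.

\bibitem{LQSY}
C.~Landim, J.~Quastel, M.~Salmhofer, and H.-T. Yau.
Superdiffusivity of asymmetric exclusion process in dimensions one and two.
{\em Comm. Math. Phys.}, 244:455--481, 2004.

\bibitem{LLP}
S.~Lepri, R.~Livi, and A.~Politi.
Thermal conduction in classical low-dimensional lattices.
{\em Phys. Rep.}, 377:1--80, 2003.

\bibitem{LS}
J.~Lukkarinen and H.~Spohn.
Anomalous energy transport in the FPU-$\beta$ chain.
{\em Comm. Pure Appl. Math.}, 61:1753--1786, 2008.

\bibitem{MPPT}
C.~Marchioro, A.~Pellegrinotti, M.~Pulvirenti, and L.~Triolo.
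Velocity of a perturbation in infinite lattice systems.
{\em J. Stat. Phys.}, 19:499--510, 1978.

\bibitem{Mazur}
P.~Mazur.
Non-ergodicity of phase functions in certain systems.
{\em Physica}, 43:533--545, 1969.

\bibitem{NR}
O.~Narayan and S.~Ramaswamy.
Anomalous heat conduction in one-dimensional momentum-conserving systems.
{\em Phys. Rev. Lett.}, 89:200601, 2002.

\bibitem{Prosen}
T.~Prosen.
Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators.
{\em Phys. Rev. E}, 89:012142, 2014.

\bibitem{PC}
T.~Prosen and D.~K. Campbell.
Momentum conservation implies anomalous energy transport in 1D classical lattices.
{\em Phys. Rev. Lett.}, 84:2857, 2000.

\bibitem{Spohn}
H.~Spohn.
Nonlinear fluctuating hydrodynamics for anharmonic chains.
{\em J. Stat. Phys.}, 154:1191--1227, 2014.

\bibitem{vB}
H.~van Beijeren.
Exact results for anomalous transport in one-dimensional Hamiltonian systems.
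{\em Phys. Rev. Lett.}, 108:180601, 2012.

\end{thebibliography}

\end{document}
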